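# A Honda–Tate theorem for K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite field $\mathbf F_q$ we determine which polynomials are the transcendental $L$-function of a K3 surface over $\mathbf F_q$. Taelman found necessary conditions and asked whether they are sufficient. We prove that they are sufficient in every degree other than 8 and 16. In those two degrees we find the exact additional condition, and we give a polynomial over $\mathbf F_2$ that violates it. The results are unconditional in every characteristic, by a new good reduction theorem for K3 surfaces.

## 1. Introduction

Let $q=p^a$, and let $X$ be a K3 surface over $\mathbf F_q$ that is not supersingular. Remove all cyclotomic factors from $\det(1-t\,\mathrm{Frob}\mid H^2(X_{\overline{\mathbf F}_q},\mathbf Q_\ell(1)))$ and call the result $L_{\rm trc}(X)$.

Taelman [T1, Theorem 1] showed that $L_{\rm trc}(X)$ is *admissible*. This means that it is a polynomial $L\in 1+t\,\mathbf Z[1/p][t]$ of degree $2m$, with $1\le m\le 10$, such that:

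1. all complex roots have absolute value 1, and none is a root of unity;
2. for some $1\le h\le m$, there are $h$ roots of $p$-adic valuation $-a/h$ and $h$ of valuation $a/h$, and the other roots are units;
3. $L=P^e$ with $P$ irreducible over $\mathbf Q$, and exactly one irreducible factor of $P$ over $\mathbf Q_p$ has roots of negative valuation.

He asked whether every admissible polynomial occurs over $\mathbf F_q$.

### Previous results

- Taelman [T1] realized $L=\prod(1-\gamma_it)$ *after an unspecified field extension*: $\prod(1-\gamma_i^nt)$ occurs over $\mathbf F_{q^n}$ for some $n$. His proof assumes a strong form of semistable reduction.
- Ito [It] removed that assumption for $p\ge7$ and in some cases for $p=5$. He also left open whether $n=1$ is possible.
- Kedlaya and Sutherland [KS] found evidence for $n=1$ by realizing 1995 polynomials of degree 20 over $\mathbf F_2$.
- Taelman [T3] described ordinary K3 surfaces over $\mathbf F_q$ by lattices, conditionally in general. That description does not say which polynomials occur.
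- Auel and Shaikh [AS] recently gave new necessary conditions on the full Weil polynomial.

### New results

Let $\gamma$ be a root of an admissible $L$. Then $F=\mathbf Q(\gamma)$ is a CM field and $\bar\gamma=\gamma^{-1}$. Call a finite prime $\mathfrak l$ of $F$ *symmetric* if $\bar{\mathfrak l}=\mathfrak l$. At such a prime $\gamma$ is a unit. Let $k(\mathfrak l)$ be its order modulo $\mathfrak l$, and let $\varphi$ be Euler's function.

**Theorem A.** *Let $q$ be any prime power and let $L$ be admissible of degree $2m$. There is a K3 surface $X$ over $\mathbf F_q$ with $L_{\rm trc}(X)=L$ if and only if*

- *$m\notin\{4,8\}$, or*
- *$F$ has a symmetric prime $\mathfrak l$ with $\varphi(k(\mathfrak l))\le 20-2m$.*

The second condition is a finite check, since $\mathfrak l$ must divide $\Phi_k(\gamma)$ for one of finitely many cyclotomic polynomials $\Phi_k$. We do not classify the cyclotomic factors that can accompany $L$.

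**Corollary B.** *(i) In every characteristic, every admissible polynomial occurs after a finite extension of the ground field.*

*(ii) The extension cannot always be avoided. The polynomial*
$$1-\tfrac52t^2+4t^4-5t^6+\tfrac{11}2t^8-5t^{10}+4t^{12}-\tfrac52t^{14}+t^{16}$$
*is irreducible and admissible for $q=2$, but it is not $L_{\rm trc}(X)$ for any K3 surface $X$ over $\mathbf F_2$.*

We also prove the following criterion. Models are allowed to be algebraic spaces.

**Theorem C.** *Let $X$ be a K3 surface over a finite extension $K$ of $\mathbf Q_p$, with $H^2(X_{\bar K},\mathbf Q_\ell)$ unramified for some $\ell\ne p$. Suppose $X_{\bar K}$ has a line bundle of square $2d>0$ with $p^2\nmid d$. Then $X$ has potentially good reduction.*

Matsumoto [Ma] proved this for $p$ large compared with the degree of a polarization. It was also known for $p\nmid 2d$, by Bragg–Yang [BY] together with the Hecke orbit theorem of D'Addezio–van Hoften [DH]. Our construction needs the cases $p=2$ and $p\mid d$.

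### Method

Honda–Tate theory descends to $\mathbf F_q$ by Weil restriction, which is unavailable for K3 surfaces. We use instead the main idea of [T2]: the models of a CM K3 surface are the lifts of its reciprocity map, and a lift may act on the Picard lattice through a finite group. In [T3] this was applied to ordinary surfaces. We apply it at every finite height, choosing the action on the Picard lattice so that the prescribed Frobenius preserves a K3 lattice.

Section 2 makes this choice. It draws on the hypergeometric lattices of Levelt and Beukers–Heckman [BH], and on the local–global methods of Bayer-Fluckiger and Taelman [BT, Ba]. Section 3 constructs the surface, assuming Theorem C. Section 4 proves necessity and Corollary B. Section 5, which is independent of the others, proves Theorem C.

## 2. Quadratic spaces with an isometry

A quadratic form $Q$ has bilinear form $(x,y)=Q(x+y)-Q(x)-Q(y)$. A lattice is *even unimodular* if $Q$ is integral on it and the bilinear form is perfect. The *index* of a real form of signature $(r,s)$ is $r-s$.

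A *pair* $(V,g)$ is a nondegenerate quadratic space over $\mathbf Q$ with a semisimple isometry whose complex eigenvalues have absolute value 1. For any prime $\ell$, including $p$, let $V_\ell^0\subset V\otimes\mathbf Q_\ell$ be the part where the eigenvalues are $\ell$-adic units. Its orthogonal complement is a sum of two dual totally isotropic subspaces.

Call the pair *good* if every $V_\ell^0$ contains a $g$-stable even unimodular $\mathbf Z_\ell$-lattice. We use three facts.

- **(G1)** A good pair contains an even unimodular $\mathbf Z$-lattice, so its index is divisible by 8.
- **(G2)** Orthogonal sums and negatives of good pairs are good. Hyperbolic pairs $A\oplus A^\vee$ are good.
- **(G3)** If $I$ is a $g$-stable totally isotropic subspace of a good pair, then $I^\perp/I$ is good. Indeed, if $M$ is even unimodular, so is $(M\cap I^\perp)/(M\cap I)$.

A pair is an orthogonal sum of spaces $V_f$, where $f$ runs over the irreducible factors of the characteristic polynomial. Put $F_f=\mathbf Q[t]/(f)$, and let $F_f^+$ be its maximal totally real subfield. If $f\neq t\pm1$, then $F_f$ is CM, and $V_f$ is the trace form of a hermitian space over $F_f$. The space $V_f\otimes\mathbf R$ splits according to the real places $\tau$ of $F_f^+$. Write $i(f,\tau)$ for the index of the $\tau$-part.

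Say that $f$ and $f'$ are *linked* if $F_f$ and $F_{f'}$ have symmetric primes over the same $\ell$ at which the reductions of $t$ have the same minimal polynomial over $\mathbf F_\ell$. All primes of $\mathbf Q$ count as symmetric. By Chebotarev's theorem every $f$ is linked to itself. Moreover:

$$\text{if }\deg f\equiv2\pmod 4,\text{ then } f\text{ is linked to }t-1\text{ or }t+1.\tag{2.1}$$

Indeed, $-1$ then fails to be a norm from $F_f$ at an odd number of real places of $F_f^+$. By Hilbert reciprocity it fails at a finite place, which must be ramified. At that place $t\equiv\bar t=t^{-1}$, so $t\equiv\pm1$.

**Lemma 2.1.** *Let $R\in\mathbf Q[t]$ be monic and separable of degree $2r\ge 0$, with all roots on the unit circle and different from $\pm1$. There is a good pair with characteristic polynomial $(t^2-1)R$ whose eigenlines for $1$ and $-1$ have signs $+1$ and $-(-1)^r$.*

*Proof.* Put $y=t+t^{-1}$. Let $\Psi\in\mathbf Z[y]$ be the primitive positive multiple of $t^{-r}R$. On $V=\mathbf Q[t]/((t^2-1)R)$, let $g$ be multiplication by $t$, and define
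$$Q(x)=\sum_{y\ne\infty}\operatorname{Res}\frac{x(t)x(t^{-1})\,dy}{(y^2-4)\Psi(y)}.$$
The numerator is a polynomial in $y$ and the poles are simple. So $Q$ is well defined, nondegenerate and $g$-invariant. The residues at $y=\pm2$ give the stated signs.

Fix $\ell$. By Hensel's lemma $\Psi=\Psi_0\Psi_1$ in $\mathbf Z_\ell[y]$, with $\Psi_0$ monic of some degree $s$ and $\Psi_1$ congruent modulo $\ell$ to a nonzero constant. Then
$$M=\mathbf Z_\ell[t]/\big((t^2-1)t^s\Psi_0(t+t^{-1})\big)$$
is a $g$-stable lattice in $V_\ell^0$.

Put $\Delta=(y^2-4)\Psi_0$. The element $\Psi_1$ is a unit in $\mathbf Z_\ell[y]/(\Delta)$. For $x\in M$, the value $Q(x)$ is the coefficient of $y^{s+1}$ in the remainder of $x(t)x(t^{-1})\Psi_1^{-1}$ modulo $\Delta$. Thus $Q$ is integral on $M$.

Since $\Psi_1$ acts invertibly on $M$, we may omit it when testing unimodularity. Then $(t^i,t^j)$ is $0$ for $|i-j|\le s$ and $1$ for $|i-j|=s+1$. The Gram matrix of $1,t,\dots,t^{2s+1}$ therefore has determinant $\pm1$. ∎

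**Lemma 2.2.** *Let $f$ and $f'$ be linked, and let $\tau,\tau'$ be real places of $F_f^+,F_{f'}^+$. There is a good pair $B\oplus B'$ such that $B$ has minimal polynomial $f$, even dimension over $F_f$, index $\pm4$ at $\tau$ and index $0$ at the other real places, and likewise for $B',f',\tau'$. The two signs can be prescribed independently.*

*Proof.* Let $w\mid\ell$ be the place of $F_f^+$ given by the link. Let $B$ be the quaternion algebra over $F_f^+$ ramified exactly at $w$ and $\tau$. It contains $F_f$. Give it the form $\pm\operatorname{Tr}_{F_f^+/\mathbf Q}\circ\operatorname{Nrd}$, and let $g$ be left multiplication by $t$. Define $B'$ in the same way, using $w'$ and $\tau'$.

Wherever $B$ splits, it is a sum of two totally isotropic left ideals, hence hyperbolic. It remains to find a stable even unimodular lattice in $B_w\oplus B'_{w'}$.

The reduced norm of $B_w$ is surjective, and right multiplication commutes with $g$. So we may replace the form by $\operatorname{Tr}(c\operatorname{Nrd})$, where $c$ generates the inverse different of $(F_f^+)_w$. The maximal order $\mathcal O\subset B_w$ is then an even $g$-stable lattice. Its dual is $\mathfrak P^{-1}$, where $\mathfrak P$ is its maximal ideal.

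Let $\kappa$ be the residue field of $w$ and $\kappa_2$ its quadratic extension. Identify $\ell^{-1}\mathbf Z_\ell/\mathbf Z_\ell$ with $\mathbf F_\ell$. The discriminant form is
$$D=\mathfrak P^{-1}/\mathcal O\cong\big(\kappa_2,\ \operatorname{Tr}_{\kappa/\mathbf F_\ell}\circ N_{\kappa_2/\kappa}\big),$$
and $g$ acts on it by the reduction $\beta\in\kappa_2$ of $t$. Define $D'$ similarly. It suffices to find a $g$-stable subspace of $D\oplus D'$ of half the dimension on which the quadratic form vanishes. Its preimage is the required lattice.

Suppose $\beta=\pm1$. The form on $D$ has $1+(|\kappa|+1)(|\kappa|/\ell-1)<|D|/\ell$ zeros, so it is the nonsplit form of its even dimension. The same holds for $D'$. Hence $D\oplus D'$ is split, and $g$ acts on it by a scalar.

Suppose $\beta\ne\pm1$. The involution of $\kappa_2/\kappa$ inverts $\beta$, so it is nontrivial on $\mathbf F_\ell(\beta)$. Hence $[\kappa_2:\mathbf F_\ell(\beta)]$ is odd. Thus $D$ and $D'$ come from hermitian spaces of odd dimension over the same finite field $\mathbf F_\ell(\beta)$, and their sum is hyperbolic. ∎

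**Proposition 2.3.** *Suppose $L=P^e$ satisfies the condition of Theorem A. There is a good pair $V=V_P\oplus N$ such that:*

- *$V_P$ has signature $(2,2m-2)$, and $g$ has characteristic polynomial $L$ on it;*
- *$N$ has signature $(1,21-2m)$, and $g|_N$ has finite order and fixes a vector of positive square.*

*Proof.* The roots of $L$ come in inverse pairs, so $L$ is monic.

**Step 1.** We find a product $C$ of distinct $\Phi_k$, with $k\ge3$, such that $\deg(LC)=2n\le20$, the irreducible factors of $LC$ are connected by links, and one of the following holds:

- (a) $n\equiv2\pmod4$;
- (b) $n\le9$, and some factor is linked to $t-\eta$ with $\eta\in\{\pm1\}$.

If $m\equiv2\pmod 4$ or $m$ is odd, take $C=1$, using (2.1) in the odd case.

Otherwise $m\in\{4,8\}$. Put $k=k(\mathfrak l)$ for the given prime $\mathfrak l\mid \ell$. If $k\le2$, take $C=1$, and (b) holds. If $k\ge3$, then $P$ is linked to $\Phi_k$: the minimal polynomial of $\gamma$ modulo $\mathfrak l$ is a self-reciprocal factor of $\Phi_k$ modulo $\ell$, so it defines a symmetric prime of $\mathbf Q(\zeta_k)$. Choose $C$ as follows. The last four rows cover $\varphi(k)=8$, which forces $m=4$.

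| $k$ | $C$ | case |
|---|---|---|
| $\varphi(k)=4,12$ | $\Phi_k$ | (a) |
| $\varphi(k)=2,6,10$ | $\Phi_k$ | (b), by (2.1) |
| $16$ | $\Phi_{16}$, linked to $t-1$ at $2$ | (b) |
| $15,30$ | $\Phi_k\Phi_{k/5}$, linked at $5$ | (b), by (2.1) |
| $24$ | $\Phi_{24}\Phi_3$, linked at $2$ | (b), by (2.1) |
| $20$ | $\Phi_{20}\Phi_5$, linked at $2$ | (a) |

In case (a) put $\eta=1$.

**Step 2.** We aim for characteristic polynomial $LC\,(t+\eta)(t-\eta)^{21-2n}$, with the following signatures. The hermitian space $V_P$ has signature $(1,e-1)$ at one real place and $(0,e)$ at the others. The fixed space of $g$ has exactly one positive direction. All other parts are negative definite. This prescribes every $i(f,\tau)$, and their sum is $-16$.

Apply Lemma 2.1 to the product of the factors of $LC$ that have odd multiplicity, so that $r\equiv n\pmod 2$. Negate the form if necessary so that the $(-\eta)$-eigenline has its prescribed sign.

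Now every $i(f,\tau)$ is correct modulo 4. For $f\ne t\pm1$ this holds because the hermitian dimension has the correct parity. For $f=t-\eta$ it then follows from (G1).

Call a change of one $i(f,\tau)$ by $\pm4$ a *move*. By (G1) the total number of moves needed is even. Lemma 2.2 performs any two moves at linked factors. It therefore performs any two moves at factors joined by a chain of links, by making two opposite moves at each intermediate factor.

In case (b) this corrects all indices. In case (a) the fixed line has index $1$, and its prescribed index is $2n-19\equiv1\pmod8$. So the number of moves needed at $t-1$ is even, and zero if $n=10$. The number needed at the factors of $LC$ is then even too, and again all indices can be corrected.

**Step 3.** All dimensions have the correct parity. If $V_f$ is too small, add hyperbolic pairs. If it is too large, it is indefinite at every real place. It is then either a hermitian space of dimension at least 3 or a rational quadratic space of dimension at least 5. By Hasse–Minkowski it has an isotropic $F_f$-line, and (G3) lowers its dimension by two. Repeating this gives the required pair. ∎

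## 3. Construction of the surface

Let $X$ be a projective complex K3 surface with CM by $E$, so that its rational transcendental lattice is one-dimensional over its field $E$ of Hodge endomorphisms. Embed $E$ in $\mathbf C$ by its action on $H^{2,0}$. Let $T$ be the torus of elements with $z\bar z=1$. Class field theory and the map $z\mapsto (z/\bar z)^{\varepsilon}$ define
$$\mathrm{rec}:\mathrm{Gal}_E\to T(\mathbf A_f)/T(\mathbf Q).$$
The sign $\varepsilon=\pm1$ depends on conventions and will not matter.

**Theorem 3.1** (Taelman [T2, Theorem 1.4]). *Let $E'\subset\mathbf C$ be finite over $E$, and let $\rho:\mathrm{Gal}_{E'}\to O(H^2(X,\hat{\mathbf Z}(1)))$ be a continuous homomorphism. Suppose that $\rho$ preserves $\operatorname{Pic}X$ and the ample cone, and acts on the transcendental part by a lift of $\mathrm{rec}$ to $T(\mathbf A_f)$. Then $\rho$ is the Galois representation of a model of $X$ over $E'$.*

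We now prove the "if" part of Theorem A. Take $(V,g)$ from Proposition 2.3, and identify $g|_{V_P}$ with $\gamma\in F$. Let $v$ be the unique place of $F$ where $\gamma$ has negative valuation. Then $v\neq\bar v$, and $\gamma$ is a unit outside $v$ and $\bar v$.

**Step 1: the CM field.** The self-adjoint $F$-linear operators on $V_P$ form an $F^+$-vector space. Its completion at the place below $v$ is $M_e(F_v)$. By weak approximation, choose such an operator $\theta$ whose characteristic polynomial is irreducible at $v$ and has distinct real roots at every real place.

Then $E=F[\theta]$ is a CM field, $V_P$ is one-dimensional over $E$, and the adjoint involution is complex conjugation. The place $v$ has a unique extension to $E$, again written $v$, and $[E_v:\mathbf Q_p]=h$. If $f_v$ is its residue degree, admissibility gives
$$\operatorname{ord}_v\gamma=-a/f_v.\tag{3.1}$$
In particular $f_v$ divides $a$. Let $K$ be the unramified extension of $E_v$ with residue field $\mathbf F_q$.

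**Step 2: the lattice.** We have $V\otimes\mathbf Q_p=(V_v\oplus V_{\bar v})\oplus V_p^0$, where $V_v$ and $V_{\bar v}$ are dual isotropic lines over $E_v$ and $E_{\bar v}$. Choose an $\mathcal O_{E_v}$-lattice in $V_v$, its dual in $V_{\bar v}$, and a $g$-stable even unimodular lattice $M\subset V_p^0$.

Let $\lambda\in N$ be a fixed vector of positive square, scaled to be primitive in $M$. If $p^2\mid Q(\lambda)$, replace $M$ by its Kneser neighbour
$$\{x\in M:(x,\lambda)\in p\mathbf Z_p\}+\mathbf Z_p\,\lambda/p.$$
This lattice is again even, unimodular and $g$-stable. Repeating the process and rescaling $\lambda$, we reach $p^2\nmid Q(\lambda)$.

At each $\ell\ne p$ choose a $g$-stable even unimodular lattice, taken from one fixed global lattice for almost all $\ell$. These choices define an even unimodular lattice $\Lambda\subset V$ of signature $(3,19)$. Rescale $\lambda$ to be primitive in $\Lambda$.

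**Step 3: the complex surface.** The space $V_P\otimes\mathbf R$ is a sum of $E$-stable planes, exactly one of which is positive. Take one of its two complex $E$-eigenlines as period. Surjectivity of the period map gives a complex K3 surface $X$ with $H^2(X,\mathbf Z(1))=\Lambda$. It is projective because $\lambda^2>0$.

The Hodge classes in $V_P$ form a proper $E$-subspace, so there are none. Thus $\operatorname{Pic}X=\Lambda\cap N$, and $X$ has CM by $E$. Changing the marking by a sign and a Weyl group element, we may assume that $\lambda$ is nef.

The isometry $g$ preserves $\operatorname{Pic}X$. It sends the ample cone to a chamber whose closure contains $\lambda$. Reflections in roots orthogonal to $\lambda$ generate a group acting transitively on these chambers. After composing $g$ with an element of this group, we may assume that $g$ preserves the ample cone. This does not change $g|_{V_P}$ or the stability of the local lattices. The new $g|_N$ has finite order, since it fixes $\lambda$ and preserves the negative definite lattice $\lambda^\perp\cap\operatorname{Pic}X$.

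**Step 4: a lift of the reciprocity map.** Extend $v$ to $\overline{\mathbf Q}\subset\mathbf C$, so that $\mathrm{Gal}_K\subset\mathrm{Gal}_E$. Let $W_K$ be the Weil group. Local class field theory and the norm give a map $z:W_K\to K^\times\to E_v^\times$. Let $\deg\sigma$ be the valuation of the image of $\sigma$ in $K^\times$. Then $\operatorname{ord}_v z(\sigma)=(a/f_v)\deg\sigma$.

For $z\in E_v^\times$, let $j(z)\in T(\mathbf A_f)$ be the idèle with components $z$ at $v$, $\bar z^{-1}$ at $\bar v$, and $1$ elsewhere. It acts trivially on $N$. Put
$$\rho(\sigma)=\big(j(z(\sigma))\,g^{\deg\sigma}\big)^{\varepsilon}.$$
By (3.1), $z(\sigma)\gamma^{\deg\sigma}$ is a unit at $v$. Hence $\rho(\sigma)$ preserves $\Lambda\otimes\hat{\mathbf Z}$.

So $\rho$ takes values in the commutative profinite group $\mathcal U$ of elements of $T(\mathbf A_f)\times\langle g|_N\rangle$ that preserve $\Lambda\otimes\hat{\mathbf Z}$. It therefore extends continuously to $\mathrm{Gal}_K$. Since $\gamma\in T(\mathbf Q)$, it lifts $\mathrm{rec}$.

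To apply Theorem 3.1 we extend $\rho$ to an open subgroup of $\mathrm{Gal}_E$. The group $T(\mathbf Q)$ is discrete in $T(\mathbf A_f)$, so there is an open subgroup $\mathcal U_0\subset\mathcal U\cap T(\mathbf A_f)$ that meets it trivially. On some open normal subgroup $\Gamma\subset\mathrm{Gal}_E$, the map $\mathrm{rec}$ has a unique lift $\rho_0:\Gamma\to\mathcal U_0$. Shrink $\Gamma$ so that $\rho(\Gamma\cap\mathrm{Gal}_K)\subset\mathcal U_0$.

By uniqueness, $\rho_0$ agrees with $\rho$ on the intersection and is invariant under conjugation. The two maps glue to a homomorphism on $\Gamma\cdot\mathrm{Gal}_K=\mathrm{Gal}_{E'}$, where $E'\subset K$ is a number field.

Theorem 3.1 gives a model of $X$ over $E'$, hence a model $X_K$ over $K$. For $\ell\ne p$, the representation $H^2(X_{\bar K},\mathbf Q_\ell(1))$ is unramified, and Frobenius acts on it as $g^{\pm1}$.

**Step 5: reduction.** By Theorem C, $X_K$ has potentially good reduction. In particular it satisfies the semistability hypothesis of Liedtke–Matsumoto. Since its cohomology is unramified, [LM, Theorem 1.3] gives a projective model over $\mathcal O_K$ whose special fibre $Y_0$ is a K3 surface with at most rational double points. Let $Y/\mathbf F_q$ be its minimal resolution. Consider the Galois-equivariant maps
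$$H^2(X_{\bar K},\mathbf Q_\ell(1))\longleftarrow H^2(Y_{0,\overline{\mathbf F}_q},\mathbf Q_\ell(1))\longrightarrow H^2(Y_{\overline{\mathbf F}_q},\mathbf Q_\ell(1)).$$
The right map is injective, with cokernel spanned by the exceptional curves. After a finite extension of $K$, simultaneous resolution [Ar] identifies the left map with the right one. So the Frobenius eigenvalues on both cokernels are roots of unity. Hence $L_{\rm trc}(Y)=L$. ∎

## 4. The obstruction

We prove the "only if" part of Theorem A. Let $X/\mathbf F_q$ have $L_{\rm trc}(X)=L$ with $m\in\{4,8\}$. Suppose that no symmetric prime satisfies the inequality.

Put $\bar X=X_{\overline{\mathbf F}_q}$ and $N=\operatorname{Pic}(\bar X)\otimes\mathbf Q$. By the Tate conjecture for K3 surfaces [M1, KM, IIK], $N$ has dimension $22-2m$. Its index is $2m-20\equiv4\pmod 8$. We will show that every $N\otimes\mathbf Q_\ell$ contains an even unimodular lattice. Then so does $N$, which is impossible with this index.

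For $\ell\ne p$, put $H_\ell=H^2(\bar X,\mathbf Z_\ell(1))$. It is even and unimodular because $\bar X$ lifts to characteristic zero [De].

Let $H_p$ be the submodule of $H^2_{\rm crys}(\bar X/W)$ on which the crystalline Frobenius equals $p$. The break points of the Newton polygon lie on the Hodge polygon. By Katz's Hodge–Newton decomposition [Ka, Theorem 1.6.1], $H_p\otimes W$ is an orthogonal direct summand. Hence $H_p$ is unimodular. Frobenius in $\mathrm{Gal}_{\mathbf F_q}$ acts on $H_p$ with those eigenvalues of $H_\ell$ that are $p$-adic units.

The lattice $H_p$ is even, also for $p=2$. To see this, take the $A_{\inf}$-cohomology of a lift of $\bar X$ to $\mathcal O_{\mathbf C_2}$. It is free, and specializes multiplicatively to crystalline cohomology over $W$ and to étale cohomology over $W(\mathbf C_2^\flat)$ [BMS, §14]. The étale form is even, and $A_{\inf}\cap2W(\mathbf C_2^\flat)=2A_{\inf}$. So the form over $A_{\inf}$ is even, and hence so is the crystalline form.

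Now fix any $\ell$. Let $H'$ be the summand of $H_\ell$ on which the Frobenius eigenvalues modulo $\ell$ have an order $k$ with $\varphi(k)\le20-2m$. This set of eigenvalues is closed under inversion. So $H'$ is an orthogonal summand, and it is even and unimodular.

Frobenius has finite order on $N$ and fixes an ample class. Its eigenvalues on $N$ therefore have degree at most $21-2m$ over $\mathbf Q$, hence at most $20-2m$. Thus $N\otimes\mathbf Q_\ell\subset H'\otimes\mathbf Q$.

The orthogonal complement of $N\otimes\mathbf Q_\ell$ in $H'\otimes\mathbf Q$ is a sum of generalized eigenspaces indexed by primes $\mathfrak l\mid\ell$ of $F$. By assumption none of these primes is symmetric. The $\mathfrak l$-part pairs only with the $\bar{\mathfrak l}$-part. Choosing one prime from each conjugate pair gives a totally isotropic subspace $I$ with $I^\perp/I\cong N\otimes\mathbf Q_\ell$. As in (G3), this space contains an even unimodular lattice. This proves Theorem A. ∎

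**Proof of Corollary B.** (i) Assume $m\in\{4,8\}$, since otherwise Theorem A applies directly. Take any symmetric prime $\mathfrak l$ and put $n=k(\mathfrak l)$. The polynomial $\prod(1-\gamma_i^nt)$ is admissible for $q^n$. The prime of $\mathbf Q(\gamma^n)$ below $\mathfrak l$ is symmetric, and $\gamma^n$ has order 1 there. Apply Theorem A.

(ii) The polynomial is $L=\frac12t^8\,\Theta(t^2+t^{-2})$, where $\Theta(s)=2s^4-5s^3+5s-1$. We have

| $s$ | $-2$ | $-1$ | $0$ | $1$ | $3/2$ | $2$ |
|---|---|---|---|---|---|---|
| $\Theta(s)$ | $61$ | $1$ | $-1$ | $1$ | $-1/4$ | $1$ |

So $\Theta$ has four roots in $(-2,2)$, and all roots of $L$ lie on the unit circle. The polynomial $\Theta$ has no rational root and reduces to the irreducible cubic $s^3+s+1$ modulo 2, so it is irreducible. Its roots are not algebraic integers, so $L$ has no cyclotomic factor.

The 2-adic Newton polygon of $L$ has vertices $(0,0),(2,-1),(14,-1),(16,0)$. The roots of negative valuation thus form one irreducible quadratic over $\mathbf Q_2$. By Kronecker's theorem every irreducible rational factor of $L$ has such a root. Hence $L$ is irreducible and admissible, with $h=2$.

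Suppose $\mathfrak l\mid\ell$ is symmetric and $k=k(\mathfrak l)$ has $\varphi(k)\le4$. Then $\gamma^2$ has order at most 6 modulo $\mathfrak l$. So $s=\gamma^2+\gamma^{-2}$ reduces to $0$, $\pm1$, $\pm2$ or a root of $s^2+s-1$. Modulo $s^2+s-1$ we have $\Theta\equiv8-11s$, which has norm 31. Together with the table, this leaves only $\ell=61$ with $k=4$, or $\ell=31$ with $k\in\{5,10\}$.

In each case $k$ divides $\ell-1$, so the reduction of $\gamma$ lies in $\mathbf F_\ell$. Complex conjugation must then both fix it and invert it. This contradicts $k>2$. ∎

## 5. Good reduction

As in [BY], we show that the points of a Shimura variety missed by K3 surfaces form a closed, Hecke-stable set. In place of the Hecke orbit conjecture we prove that such a set, if nonempty, contains a supersingular point. This intermediate goal goes back to Chai [Ch]. We also show that no supersingular point is missed.

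Put $\mathbf F=\overline{\mathbf F}_p$, $W=W(\mathbf F)$ and $K_0=W[1/p]$, and embed $\bar K_0$ in $\mathbf C$. Fix $d$ with $p^2\nmid d$. The moduli spaces below are defined over $\mathbf Z_{(p)}$, and we view them over $W$.

### 5.1. Results used

**(a) Moduli** [De; O1, §2]. Let $\mathcal M$ be the stack of K3 surfaces with a primitive nef class $\lambda$ of square $2d$. It is a Deligne–Mumford stack of finite type, flat and a local complete intersection of relative dimension 19. It is smooth outside finitely many supersingular points. Hence its local rings are factorial, and finite étale covers of its smooth locus extend [SGA2, XI 3.14 and X 3.4].

**(b) Kuga–Satake** [M1; KM, Appendix A and erratum; IIK, §§4–5]. Let $\Lambda_d=\lambda^\perp$ in the K3 lattice and $G=\operatorname{GSpin}(\Lambda_d\otimes\mathbf Q)$. Embed $\Lambda_d$ in a rank 22 lattice that is self-dual at $p$, by replacing its summand $\langle-2d\rangle$ with $\left(\begin{smallmatrix}-2d&1\\1&-2p\end{smallmatrix}\right)$.

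The GSpin Shimura variety of the larger lattice has a smooth integral model $\tilde S$ of relative dimension 20. It is finite over a moduli scheme $\mathcal A$ of principally polarized abelian varieties with level structure prime to $p$. Let $S$ be the normalization of $\tilde S$ in the Shimura variety of $G$. We fix an odd prime $\ell\nmid pd$, and take the level of $S$ hyperspecial at $\ell$ and sufficiently small away from $p\ell$.

There are a finite étale cover $M\to\mathcal M$ and a quasi-finite morphism $\pi:M^{\rm sm}\to S$ extending the period map. It is surjective on generic fibres. It identifies the étale local systems attached to $\Lambda_d$ with primitive cohomology. By the Torelli theorem, each $y\in S(\bar K_0)$ determines a quasi-polarized K3 surface $X_y$.

**(c) The crystal** [M2, §4; KM, Appendix A; IIK, §4]. The scheme $\tilde S_{\mathbf F}$ carries a self-dual crystal $H$ of rank 22 with Frobenius $\phi$ on $H[1/p]$. At each closed point, in a suitable basis $e_0,\dots,e_{21}$,
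$$\phi=u\cdot\operatorname{diag}(p^{-1},1,\dots,1,p)\cdot\sigma,\qquad u\in \mathrm{GL}_{22}(W).$$
The Hodge filtration is $\omega=\langle e_{21}\rangle\subset\omega^\perp=\langle e_1,\dots,e_{21}\rangle$. The line bundle $\omega$ is ample. The Kodaira–Spencer map identifies the tangent bundle with $\operatorname{Hom}(\omega,\omega^\perp/\omega)$. A point is *supersingular* if all slopes of $\phi$ vanish, or equivalently if its abelian variety is supersingular.

**(d) Compactification** [M3]. The scheme $S$ is open and dense in a normal, flat, projective $W$-scheme whose boundary has fibres of dimension at most 1.

**(e) Supersingular surfaces.** Every supersingular K3 surface over $\mathbf F((t))$ has potentially good reduction. This is [RZS, Theorem 3] for $p\ge5$ and [BL, §5] for $p\ge3$. For $p=2$ it follows from the theorem of Rudakov and Shafarevich that the period map for marked supersingular K3 surfaces is an isomorphism, the underlying period space being projective ([RS]; see also [EHS, §6]). The two usual meanings of "supersingular" agree, by the Tate conjecture.

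**(f) Flops** [LM, §4; CLL]. If a K3 surface with a nef and big class $\lambda$ has potentially good reduction, the smooth model can be chosen with $\lambda$ nef on the special fibre. One flops a $(-2)$-curve on which $\lambda$ is negative. This reflects $\lambda$ and lowers its degree against a fixed ample class of the special fibre, so the process stops. Since $p^2\nmid d$, a primitive $\lambda$ of square $2d$ stays primitive.

### 5.2. The supersingular locus

The following argument is modelled on [O2]. We include it to cover $p=2$.

**Lemma 5.1.** *There are reduced closed subschemes $\tilde S_{\mathbf F}=Y_1\supset\dots\supset Y_{12}$ such that $Y_{i+1}$ is the zero set in $Y_i$ of a section of a positive power of $\omega$, and $Y_{12}$ is the supersingular locus. Moreover $\dim Y_{12}\le18$.*

*Proof.* At a closed point, $H^1=\{x\in H:\phi x\in H\}$ is the preimage of $\omega^\perp$. Put $E_0=pH$ and $E_i=pH+\phi(E_{i-1})$.

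Suppose $E_{i-1}\subset H^1$, as holds for $i=1$. Then $p\phi^i$ maps $H$ into $E_i\subset H$, and maps $H^1$ into $E_{i-1}$. It induces a $\sigma^i$-linear endomorphism $a_i$ of $H/H^1=\omega^{-1}$.

If $a_i=0$, then $E_i\subset H^1$ and we continue. If $a_i\neq0$, then $p\phi^i$ is integral and not topologically nilpotent, so the least slope of $\phi$ is $-1/i$. This slope has multiplicity at least $i$, and self-duality gives $i\le11$. If all $a_i$ vanish, then all slopes are nonnegative, hence zero.

The construction works over the Witt vectors of the perfection of the locus $Y_i=\{a_1=\dots=a_{i-1}=0\}$. It makes $a_i$ a section of $\omega^{p^i-1}$ on that perfection. A $p$-power of this section descends to $Y_i$. This proves the first claim.

Let $D\subset Y_{12}$ be smooth, irreducible and locally closed. Define the $E_i$ on a smooth local lift of $D$ with a lift of Frobenius. After shrinking $D$, the image $\bar E$ of $E_2$ modulo $p$ is a horizontal subbundle of $\omega^\perp$ of rank 1 or 2. If it has rank 1, then $\phi E_1\subset E_1$ at a general point. This gives $E_1\subset pH+p\phi^{-1}H$, that is, $\bar E=\omega$.

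If $\omega\subset\bar E$, the Kodaira–Spencer map sends $T_D$ into $\operatorname{Hom}(\omega,\bar E/\omega)$, so $\dim D\le1$. Otherwise $\bar E$ generically has rank 2 in $\omega^\perp/\omega$. Differentiating $(\omega,\bar E)=0$ shows that the image of $T_D$ is orthogonal to $\bar E$. Hence $\dim D\le18$. ∎

**Lemma 5.2.** *The map $\pi$ extends to $M$, and $U=\pi(M_{\mathbf F})$ is open in $S_{\mathbf F}$. A point of $M(\mathbf F)$ is supersingular exactly when its image is. If $y\in S(\bar K_0)$ reduces to $x\in S(\mathbf F)$, then $X_y$ has potentially good reduction if and only if $x\in U$.*

*Proof.* Work on a connected affine étale chart $M'$ of $M$. Let $\Gamma\subset M'\times S$ be the closure of the graph of $\pi$. The $\ell$-adic local system of the Kuga–Satake abelian scheme extends to $M'$ by (a). The Néron–Ogg–Shafarevich criterion and the finiteness of $S\to\mathcal A$ then show that $\Gamma\to M'$ is proper.

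A point $(b,x)\in\Gamma(\mathbf F)$ lifts to the integers of a finite extension of $\mathbf Q_p$. By (b), Frobenius then has the same eigenvalues on primitive cohomology at $b$ and on $\Lambda_d\otimes\mathbf Q_\ell$ at $x$. On both sides, supersingularity means that these are roots of unity. So $b$ is supersingular exactly when $x$ is.

The exceptional locus of $\Gamma\to M'$ lies over finitely many supersingular points. It has dimension at most 18 by Lemma 5.1, while $\dim\Gamma=20$. Since $M'$ is locally factorial, a nonempty exceptional locus has pure codimension one [EGA IV, 21.12.12]. So it is empty, and $\pi$ extends.

The extension is quasi-finite, and each component of $M$ dominates a component of the normal scheme $S$. So $\pi$ is universally open. If $x\in U$, the integral point defined by $y$ therefore lifts to $M$ after a finite extension. The converse follows from (f) and the finiteness of $M\to\mathcal M$. ∎

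**Lemma 5.3.** *The supersingular locus $S^{\rm ss}$ is contained in $U$.*

*Proof.* The set $U\cap S^{\rm ss}$ is the image of the supersingular locus of $M$. It is open in $S^{\rm ss}$. It is also closed, by (e), (f) and the valuative criterion.

Let $S_0$ be a connected component of $S$. The Picard lattice of a supersingular K3 surface of Artin invariant 1 contains a hyperbolic plane. So this surface has a primitive nef class of square $2d$. Lift the pair to characteristic zero by (a). The complex moduli space is connected, so the lift is $X_y$ for some point $y$ of $S_0$. Hence $U$ meets $S_0^{\rm ss}$, and it suffices to show that $S_0^{\rm ss}$ is connected.

We use Grothendieck's connectedness theorem [SGA2, XIII 2.1 and 2.3]. The compactification of $S_0$ is integral of relative dimension 19, so its special fibre is connected in dimension 18. Taking the zero set of a section of an ample bundle lowers this number by at most one.

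Let $x,x'\in S_0^{\rm ss}(\mathbf F)$. By (d), we can choose two hypersurface sections through $x$ and $x'$ whose intersection misses the boundary. Cut this intersection successively by the eleven sections of Lemma 5.1. The result is a connected subset of $S_0^{\rm ss}$ containing $x$ and $x'$. ∎

### 5.3. Hecke orbits

Varying the level $\mathcal K\subset G(\mathbf Q_\ell)$ gives a tower of finite étale covers of $S$, on which $G(\mathbf Q_\ell)$ acts. A *Hecke orbit* is the image in $S$ of an orbit in this tower. Supersingularity is constant on Hecke orbits. The closure of a Hecke orbit is Hecke-stable, because the projections are open.

**Lemma 5.4.** *If $x\in U(\mathbf F)$ is not supersingular, then its Hecke orbit lies in $U$.*

*Proof.* We follow the method of [BY]. Any two self-dual lattices in $\Lambda_d\otimes\mathbf Q_\ell$ are joined by a chain of $\ell$-neighbours. Hecke translates with the same lattice have lifts with the same K3 surface. By Lemma 5.2 it is therefore enough to treat one neighbour step, from $x$ to $x'$.

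The point $x$ comes from a K3 surface of finite height. This surface has a projective lift $\mathcal X$ to a finite extension $\mathcal O$ of $W$, to which all its line bundles extend ([LiM, §4]; [IIK]). Let $y$ be the corresponding lift of $x$. Then $x'$ has a lift $y'$ whose Hodge lattice is a neighbour of $\Lambda=H^2(X_y(\mathbf C),\mathbf Z)$:
$$\Lambda'=\{c\in\Lambda:(c,b)\in\ell\mathbf Z\}+\mathbf Z\,b/\ell,\qquad b\in\Lambda\setminus\ell\Lambda,\quad b^2\in2\ell^2\mathbf Z.$$

Take the $B$-field $b/\ell$ and the primitive isotropic twisted Mukai vector $\mathbf v=(\ell,b,b^2/2\ell)$. The map $(r,c,s)\mapsto c-rb/\ell$ is a Hodge isometry $\mathbf v^\perp/\mathbf Z\mathbf v\cong\Lambda'$. By Yoshioka [Yo, Theorem 3.19], the moduli space of stable twisted sheaves with vector $\mathbf v$, for a general polarization, is a K3 surface with this Hodge lattice. By Torelli it is $X_{y'}$.

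By smooth and proper base change, the class of $b$ modulo $\ell$ extends to a $\mu_\ell$-gerbe on $\mathcal X$. Choose a $\mathbf v$-general polarization on the special fibre. It extends to $\mathcal X$. Since $\mathbf v$ is primitive and of rank $\ell$, semistable sheaves are stable on both fibres. So the relative moduli space of twisted sheaves is proper over $\mathcal O$ [Li].

It is also smooth. The determinant lifts, and the trace-free part of $\operatorname{Ext}^2(\mathcal E,\mathcal E)$ vanishes for stable $\mathcal E$, by Serre duality and $\ell\ne p$. Thus $X_{y'}$ has good reduction, and $x'\in U$. ∎

**Lemma 5.5.** *Every nonempty closed Hecke-stable subset of $S_{\mathbf F}$ contains a supersingular point.*

*Proof.* Let $Z$ be a minimal such subset. Hecke correspondences preserve the Ekedahl–Oort strata of $\mathcal A$, so by minimality $Z$ maps into one stratum. These strata are quasi-affine [Oo], so $Z$ is quasi-affine.

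*Suppose $Z$ is finite.* Take a point of the tower over $x\in Z$. Its stabilizer is cocompact in $G(\mathbf Q_\ell)$, and consists of self-quasi-isogenies of the abelian variety $A_x$. These commute with the Frobenius $\alpha\in G(\mathbf Q_\ell)$ of $A_x$ over a large finite field. So the conjugacy class of $\alpha$ is bounded.

An element whose conjugates under a split torus are bounded commutes with that torus. Split tori generate the derived group of $G_{\mathbf Q_\ell}$, so $\alpha$ is central. It is therefore a scalar, and $A_x$ is supersingular.

*Suppose $\dim Z>0$.* We derive a contradiction. At each level $\mathcal K$, let $\bar Z_{\mathcal K}$ be the normalization of the minimal compactification of $\mathcal A$ in the function fields of $Z_{\mathcal K}$. These are normal projective schemes, and $G(\mathbf Q_\ell)$ acts on their tower. Since $Z$ has nonconstant functions on a component, the boundary contains a divisor. Let $z$ be a geometric point of the tower above the generic point of such a divisor.

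The stabilizer of $z$ in $\mathcal K$ is the image of the inertia group of a discrete valuation, at which the abelian variety does not have potentially good reduction. By the semistable reduction theorem, for small $\mathcal K$ this stabilizer is $\exp(\mathbf Z_\ell\nu)$. Here $\nu\in\operatorname{Lie}G_{\mathbf Q_\ell}$ is nonzero, and $\nu^2=0$ on the Tate module. We also take $\mathcal K$ to act trivially modulo $\ell$ on the Tate module.

Let $R$ be the group of $\mathbf Q_\ell$-points of the unipotent radical of the Jacobson–Morozov parabolic of $\nu$ in $G$. It contains $\exp(\mathbf Q_\ell\nu)$. It has dimension at least 2, since $G$ has type $B_{10}$. It acts trivially on the graded pieces of the filtration $\operatorname{im}\nu\subset\ker\nu$.

In the minimal compactification of the Siegel tower, the unipotent radical attached to a boundary stratum fixes that stratum pointwise (see [FC, V.2]). So $R$ fixes the image of $z$ there. Since $\bar Z_{\mathcal K}$ is finite over the Siegel compactification, $Rz$ meets only finitely many $\mathcal K$-orbits. Let $r_1z,\dots,r_sz$ represent them.

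Let $r\in R$, and write $rz=kr_iz$ with $k\in\mathcal K$. The element $k$ conjugates the inertia group at $r_iz$ to that at $rz$. Both give the filtration $\operatorname{im}\nu\subset\ker\nu$, so $k$ preserves it. Hence $u=r_i^{-1}k^{-1}r$ has the same eigenvalues as $k^{-1}$.

In particular $u$ lies in a compact subgroup, so $u^n\in\mathcal K$ for some $n\geq1$. Since $u$ fixes $z$, we get $u^n\in\exp(\mathbf Z_\ell\nu)$. The eigenvalues of $u$ are thus roots of unity congruent to 1 modulo $\ell$, so they equal 1. Taking logarithms gives $u\in\exp(\mathbf Q_\ell\nu)$, and then $k\in R$. We have shown that
$$R=\bigcup_{i=1}^s(R\cap\mathcal K)\,r_i\exp(\mathbf Q_\ell\nu).$$
So $R/\exp(\mathbf Q_\ell\nu)$ is compact. But it is homeomorphic to $\mathbf Q_\ell^{\dim R-1}$, a contradiction. ∎

### 5.4. Proof of Theorem C

Suppose that $S_{\mathbf F}\setminus U$ has a closed point. By Lemma 5.3 it is not supersingular. By Lemma 5.4 its Hecke orbit misses $U$, and so does the closure of that orbit. By Lemma 5.5 the closure contains a supersingular point, contradicting Lemma 5.3. Hence $U=S_{\mathbf F}$.

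Now let $X/K$ be as in the theorem. Divide the given class to make it primitive, and apply a sign and reflections to make it nef. We still have $p^2\nmid d$. Then $X=X_y$ for a point $y$ defined over a finite extension of $K$.

Inertia acts trivially on primitive cohomology, so it acts by scalars on the Tate module of the Kuga–Satake abelian variety. By Grothendieck's monodromy theorem it acts through a finite group. So this abelian variety has potentially good reduction, and $y$ reduces to a point of $S_{\mathbf F}=U$.

By Lemma 5.2, $X$ acquires good reduction over a finite extension of $K_0$. The resulting integral point of $\mathcal M$ lifts to an affine étale chart defined over $\mathbf Z_p$, where its coordinates are algebraic over $K$. It is therefore defined over the integers of a finite extension of $K$. ∎
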